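# The Strong Macdonald Conjecture over the Integers

Claude

*Autonomous unpublished manuscript*

**Introduction**

Fishel, Grojnowski and Teleman [FGT1], [FGT2] proved the *strong Macdonald conjecture*: over $\mathbb C$, the cohomology of the Lie algebra $\mathfrak g[z]/z^n$ is an exterior algebra on $n\cdot\operatorname{rank}\mathfrak g$ generators. This note determines exactly the fields over which their theorem holds. For a simple, simply connected Chevalley group with Coxeter number $h$, we show that the integral cohomology of $\mathfrak g[z]/z^n$ has $p$-torsion *if and only if*

$$p\le \max\{h,\ n(h-1)\},$$

and that it becomes the predicted exterior algebra once these primes are inverted. Along the way we prove the super-algebra form of the conjecture in all very good characteristics, as well as a multiplicative version. The argument uses no harmonic theory, and gives a new proof over $\mathbb C$.

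**1. The Integral Strong Macdonald Theorem**

*1.1. Notations*

Let $G$ be a simple, simply connected Chevalley group scheme over $\mathbb Z$, of rank $\ell$, with exponents $m_1\le\dots\le m_\ell=h-1$. Fix a split maximal torus and a Borel subgroup $T\subset B$, and write $\mathfrak t\subset\mathfrak b\subset\mathfrak g$ for the Lie algebras. Call $W$ the Weyl group, $X$ the weight lattice, $\omega_i$ the fundamental weights and $\rho$ their sum. A dominant weight is written $\lambda=\sum\lambda_i\omega_i$.

Unless another ring is indicated, we work over a field $k$ of characteristic $p\ge0$, which may be taken algebraically closed in the proofs. Let $\mathbf G=G[[z]]$ and $\mathbf T=T[[z]]$ be the arc group schemes; $H^*(\mathbf G;V)$ denotes algebraic group cohomology. Functions and cochains are graded by *$z$-weight*, the coefficient of $z^j$ having weight $j$. (This is opposite to the sign in [FGT1].) A prime on a power series denotes $d/dz$.

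We call $p$ *very good* if it is zero, or is a good prime which, in type $A_\ell$, does not divide $\ell+1$. All primes $p>h$ are very good. Two standard facts hold in very good characteristic:

- The ring $\mathcal O(\mathfrak g)^G$ restricts isomorphically to $\mathcal O(\mathfrak t)^W$. It is a polynomial ring on homogeneous generators $\Phi_i$ of degrees $m_i+1$, whose Jacobian on $\mathfrak t$ is not identically zero ([D]; [J], §7).
- There is a conjugation-equivariant morphism $\varphi:G\to\mathfrak g$ with $\varphi(1)=0$ and $d\varphi_1=\mathrm{Id}$ ([BR], §9.3).

*1.2. Background*

The conjecture was stated by Hanlon [H]. Feigin [F] reduced it to a statement about the graded Lie algebra $\mathfrak g[z,s]$, with $s$ odd, and the latter was settled in [FGT1] by a Laplacian computation. Slofstra [S] extended that computation to parahoric and twisted algebras over $\mathbb C$. These proofs rest on the positivity of a hermitian metric. They imply the result for all large $p$, but do not identify the exceptional primes.

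For $n=1$, the modular answer goes back to Friedlander and Parshall [FP], by way of the cohomology of the Frobenius kernel, which is known for $p>h$ [AJ]; see also [EH]. Dotto and Le Hung [DL] treat a related first-order truncation of the Iwahori nilradical, for $p>h+1$. We know of no earlier determination of the exceptional primes for general $n$.

Our starting point is the Peter–Weyl theorem for $\mathbf G$ of E. Feigin, Khoroshkin and Makedonskyi [FKM], a companion of BGG reciprocity for current algebras [CI]. A theorem of Bianchi, Macedo and Moura [BMM] lets us move it to characteristic $p$. We then compute $H^*(\mathbf G;\mathcal O(\mathbf G))$ one Peter–Weyl layer at a time, in the spirit of the additivity of Hochschild homology [K], and linearize at the identity.

In characteristic $p$, group and Lie algebra cohomology differ, so Feigin's spectral sequence no longer finishes the proof. We keep his resolution, but compare it with an explicit model in *equivariant* cohomology. The equivariant complex is that of [BSS]; see [To] for the related de Rham theory of classifying stacks in characteristic $p$.

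*1.3. Statements*

**(1.3.1) Theorem.** *Let $n\ge1$ and $N=\max\{h,\,n(h-1)\}$.*

*(i) Over $\mathbb Z[1/N!]$, and over every field of characteristic $0$ or $p>N$, the ring $H^*(\mathfrak g[z]/z^n)$ is an exterior algebra on $n\ell$ generators. Each exponent $m$ contributes $n$ of them, of degree $2m+1$ and of $z$-weights $0,\ mn+1,\dots,mn+n-1$.*

*(ii) Over a field of characteristic $0<p\le N$, we have $\dim H^*(\mathfrak g[z]/z^n)>2^{n\ell}$.*

*Thus, the cohomology over $\mathbb Z$ has $p$-torsion precisely when $p\le N$.* ✠

*(1.3.2) Remarks.* (i) Part (i) extends to split reductive groups, with $h$ the largest Coxeter number of a simple factor. Indeed, over $\mathbb Z[1/h!]$ the Lie algebra is the sum of an abelian one and of algebras of the kind above. Extending scalars to $\mathbb C$ recovers Theorem (2.3.1) of [FGT1].

(ii) Let $\mathfrak o$ be the ring of integers of a number field, and $e$ its largest ramification index above $p$. Then $\mathfrak o\otimes\overline{\mathbb F}_p$ is a product of truncated polynomial rings, whose lengths are the ramification indices. By the Künneth formula, the integral cohomology of the Lie ring $\mathfrak g\otimes\mathfrak o$ has $p$-torsion if and only if $p\le\max\{h,\,e(h-1)\}$.

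*1.4. The super-algebra form*

Over $\mathbb C$, the restricted cohomology of the pair $(\mathfrak g[z,s],\mathfrak g)$ equals $H^*(\mathbf G;\mathcal O(\mathfrak g[[z]]))$, by [FGT1], (2.9.1). We must use the second description in characteristic $p$, where all $p$th powers are invariant under the Lie algebra.

Let $Y$ be $\mathfrak g$ or $G$, with the right action $x\cdot g=g^{-1}xg$. An invariant function $f$ on $Y$ has an equivariant derivative $Df:Y\to\mathfrak g^*$; on $G$, we differentiate along left-invariant vector fields. For $x\in Y[[z]]$ and $g\in\mathbf G$, put

$$S_f=f(x)=\sum_{j\ge0}S_f(j)z^j,\qquad E_f=\langle Df(x),\,g'g^{-1}\rangle=\sum_{j\ge1}E_f(j)z^{j-1}.\tag{1.4.1}$$

The $S_f(j)$ are invariant functions on $Y[[z]]$. The $E_f(j)$ are 1-cocycles of $\mathbf G$ with values in $\mathcal O(Y[[z]])$, because the Leibniz rule gives $E_f(x,g_1g_2)=E_f(x,g_1)+E_f(x\cdot g_1,g_2)$. Both have $z$-weight $j$. Below, a *free* algebra is polynomial on its even generators and exterior on its odd ones, and a *monomial* has no repeated odd factor.

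**(1.4.2) Theorem.** *In very good characteristic, $H^*(\mathbf G;\mathcal O(\mathfrak g[[z]]))$ is the free algebra on the classes $S_i(j):=S_{\Phi_i}(j)$, $j\ge0$, and $E_i(j):=E_{\Phi_i}(j)$, $j\ge1$, where $1\le i\le\ell$.* ✠

We deduce this from its multiplicative version.

**(1.4.3) Theorem.** *Let $p$ be arbitrary, except that $p\ne2,3$ in type $G_2$. For the conjugation action, $H^*(\mathbf G;\mathcal O(\mathbf G))$ is the free algebra on the $S_\chi(j)$, $j\ge0$, and $E_\chi(j)$, $j\ge1$, as $\chi$ runs through the characters $\chi_1,\dots,\chi_\ell$ of the fundamental Weyl modules of $G$.* ✠

*(1.4.4) Remark.* Some hypothesis is needed in (1.4.2). Totaro [To] shows that $H^{>0}(G;\mathcal O(\mathfrak g))\ne0$ at the torsion primes of the group $G$, so the statement fails there in $z$-weight zero. We leave (1.4.2) undecided at the other primes which are not very good: $p\mid\ell+1$ in type $A_\ell$, $p=2$ in type $C_\ell$, and $p=3$ in type $G_2$. These cases do not affect (1.3.1).

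The bound $N$ also serves for the Iwahori subalgebra $\mathfrak B=\mathfrak b\oplus z\mathfrak g[z]$. Over $\mathbb C$, the next result is in [S].

**(1.4.5) Theorem.** *If $p=0$ or $p>N$, then $H^*(\mathfrak B/z^n\mathfrak B)$ is the tensor product of the coinvariant algebra $\mathcal O(\mathfrak t)/(\Phi_1,\dots,\Phi_\ell)$, with $\mathfrak t^*$ in degree $2$ and $z$-weight $n$, and an exterior algebra. The latter has $\ell$ generators of degree $1$ and weight $0$ and, for each exponent $m$, generators of degree $2m+1$ and weights $mn+1,\dots,mn+n-1$.* ✠

*1.5. Proof of the truncated version*

We grant (1.4.2) for now, and assume in this subsection that $p=0$ or $p>h$.

The *Weil algebra* $\mathcal W$ of $\mathfrak g[[z]]$ is free on the components of two $\mathfrak g$-valued series, $\psi=\sum_{j\ge0}\psi(j)z^j$ in degree 1 and $\sigma=\sum_{j\ge0}\sigma(j)z^j$ in degree 2, with

$$d\psi=\sigma-\tfrac12[\psi,\psi],\qquad d\sigma=-[\psi,\sigma].$$

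It is also free on the components of $\psi$ and $d\psi$. Since $\psi$ is odd, this gives $H^*(\mathcal W)=k$ in positive characteristic as well.

Let $C$ be the quotient of $\mathcal W$ by the relations $\sigma(j)=0$, $j<n$. This is the cochain algebra of Feigin's resolution $(\mathfrak g[z,s],\ \partial s=z^n)$. It is the tensor product of the Koszul complex of $\mathfrak g[z]/z^n$, generated by the $\psi(j)$ with $j<n$, and the contractible algebra on the $\psi(j),d\psi(j)$ with $j\ge n$. Hence $H^*(C)=H^*(\mathfrak g[z]/z^n)$.

Evaluated on $\sigma$, the invariant $S_i(j)$ is a cocycle of degree $2m_i+2$ in $\mathcal W$. It vanishes in $C$ if $j<n(m_i+1)$. Adjoin to $\mathcal W$ odd generators $\eta_i(j)$, of $z$-weight $j$, to form

$$F=\mathcal W\otimes\Lambda(\eta),\qquad d\eta_i(j)=S_i(j),\qquad\text{for } j=0\ \text{ and for }\ nm_i<j<n(m_i+1).\tag{1.5.1}$$

Sending the $\eta$'s to zero defines a map of differential algebras $\kappa:F\to C$. Choose $T$-invariant $y_i(j)\in\mathcal W$, of $z$-weight $j$, with $dy_i(j)=S_i(j)$. Then $F=\mathcal W\otimes\Lambda(\eta-y)$ as a differential algebra. So $H^*(F)$ is the exterior algebra described in (1.3.1), with trivial $T$-action. We must decide when $\kappa$ is a quasi-isomorphism.

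The de Rham complex $\Omega$ of $\mathbf G$ is a differential graded Hopf algebra. The gauge transformations

$$\psi\mapsto g^{-1}\psi g+g^{-1}dg,\qquad\sigma\mapsto g^{-1}\sigma g,\qquad\eta\mapsto\eta\tag{1.5.2}$$

make $\mathcal W$, $F$ and $C$ into differential graded $\Omega$-comodule algebras, compatibly with $\kappa$. Setting $dg=0$ recovers the adjoint action of $\mathbf G$.

For a differential graded $\Omega$-comodule $M$, bounded below, let $\mathcal A(M)=\bigoplus_{r\ge0}M\otimes\Omega^{\otimes r}$. Its differential is $\mathbf d=\delta+(-1)^rd$, where $\delta$ is the group coboundary. We call $r$ the *cochain degree*, and the degree in $M\otimes\Omega^{\otimes r}$ the *form degree*. The cohomology of $\mathcal A(M)$ is the *equivariant cohomology* $H^*_\Omega(M)$. Projection to $r=0$ gives a natural *edge map* $H^*_\Omega(M)\to H^*(M)$, compatible with long exact sequences.

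**(1.5.3) Lemma.** *Suppose that $T$ acts trivially on $H^*(M)$. Then either $H^*(M)$ and $H^*_\Omega(M)$ both vanish, or they have the same lowest degree, and the edge map is injective in that degree.*

**(1.5.4) Lemma.** *The map $H^*_\Omega(F)\to H^*_\Omega(C)$ is surjective. It is bijective if $p=0$ or $p>n(h-1)$. Otherwise, let $m$ be the least exponent with $nm\ge p$. Then the kernel vanishes below degree $2m+1$, and contains in that degree a non-zero class coming from $H^*_\Omega(\mathcal W)$.*

**(1.5.5) Lemma.** *If $p=0$ or $p>N$, then $T$ acts trivially on $H^*(\mathfrak g[z]/z^n)$.*

*Proof of Theorem (1.3.1.i).* Let $p=0$ or $p>N$, and let $K$ be the cone of $\kappa$. By (1.5.5), $T$ acts trivially on $H^*(K)$. By (1.5.4), $H^*_\Omega(K)=0$. So $K$ is acyclic by (1.5.3), which proves the theorem over fields.

The Betti numbers are now the same over all residue fields of $\mathbb Z[1/N!]$. The cohomology over that ring is therefore a free module, and commutes with base change. Its module of indecomposables has constant fibre dimension in each degree and weight, so it is free too. Lift a homogeneous basis. The lifts have odd degree, and square to zero because 2 is invertible. The exterior algebra on them maps onto the cohomology and has the same rank, so the map is an isomorphism. ✠

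*Proof of Lemma (1.5.3).* Take $d$-cohomology first in $\mathcal A(M)$, so that the $r$th column of $E_1$ is $H^*(M)\otimes H^*(\Omega)^{\otimes r}$. This vanishes if $M$ is acyclic. Otherwise, let $a$ be the lowest degree of $H^*(M)$. Then $H^*_\Omega(M)$ vanishes below degree $a$, and the edge map identifies $H^a_\Omega(M)$ with the kernel of $\delta:H^a(M)\to H^a(M)\otimes H^0(\Omega)$. As $H^0(\Omega)\subset\mathcal O(\mathbf G)$, this kernel is $H^a(M)^{\mathbf G}$.

The pro-unipotent kernel of $\mathbf G\to G$ has non-zero invariants in $H^a(M)$. They form a $G$-module whose only weight is zero, which is a trivial module. So $H^a(M)^{\mathbf G}\ne0$. ✠

*Proof of Lemma (1.5.4).* For $M=\mathcal W$, $F$ or $C$, the cup product makes $\mathcal A(M)$ an associative differential algebra. The $S_i(j)$ and $\eta_i(j)$ are graded-central in it, being invariant 0-cochains. Define $e_i(j)\in\mathcal W$ by $\sum e_i(j)z^{j-1}=\langle D\Phi_i(\sigma),\psi'\rangle$, and view $E_i(j)$ as a 1-cochain, with $x=\sigma$. We check in the Appendix that

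$$\tilde E_i(j):=E_i(j)+e_i(j)\quad\text{satisfies}\quad\mathbf d\tilde E_i(j)=j\,S_i(j).\tag{1.5.6}$$

In $C$, the series $D\Phi_i(\sigma)$ is divisible by $z^{nm_i}$. So $\tilde E_i(j)$ vanishes in $\mathcal A(C)$ for $j\le nm_i$.

Let $R$ be the free algebra on symbols $S_i(j)$ and $E_i(j)$, of degrees $2m_i+2$ and $2m_i+1$, with $dE_i(j)=jS_i(j)$ and $dS_i(j)=0$. Let $R_F=R\otimes\Lambda(\eta)$, as in (1.5.1). Let $R_C$ be the quotient of $R$ by the $S_i(j)$ with $j<n(m_i+1)$ and the $E_i(j)$ with $j\le nm_i$. Order the symbols, and send each ordered monomial to the corresponding cup product of $S$'s, $\tilde E$'s and $\eta$'s. By (1.5.6) and centrality, we obtain chain maps

$$R\to\mathcal A(\mathcal W),\qquad R_F\to\mathcal A(F),\qquad R_C\to\mathcal A(C),$$

compatible with $\mathcal W\to F\to C$.

We claim that they are quasi-isomorphisms. Filter the targets by form degree. Filter the sources by giving $S_i$, $\eta_i$, $E_i$ the form degrees $2m_i+2$, $2m_i+1$, $2m_i$. These filtrations are finite in each total degree. On the associated graded complexes, the differential is zero in the source and $\delta$ in the target, and $\tilde E$ becomes $E$.

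If we forget $d$, then $\Omega$ is the ring of functions on the graded group $\mathbf G\ltimes\mathfrak g[[z]][1]$. The second factor translates $\psi$ simply transitively and fixes $\sigma$ and $\eta$. Thus $M$ is induced from the $\mathbf G$-module $M/(\psi)$. By Shapiro's lemma, setting $\psi=0$ and $dg=0$ identifies the $\delta$-cohomology with $H^*(\mathbf G;M/(\psi))$. In our three cases, $M/(\psi)$ is

$$\mathcal O(\mathfrak g[[z]]),\qquad\mathcal O(\mathfrak g[[z]])\otimes\Lambda(\eta),\qquad\mathcal O(z^n\mathfrak g[[z]]).$$

The equivariant isomorphism $z^n\mathfrak g[[z]]\cong\mathfrak g[[z]]$ turns $S_i(j)$ and $E_i(j)$ into $S_i(j-nm_i-n)$ and $E_i(j-nm_i)$. In each case, (1.4.2) says that our monomials form a basis of the $\delta$-cohomology. This proves the claim.

Finally, $R_F\to R_C$ is the tensor product, over all $(i,j)$, of the following maps, where $dE=jS$ and $d\eta=S$.

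| Range of $j$ | Factor of $R_F$ | Factor of $R_C$ |
|---|---|---|
| $j=0$ | $k[S]\otimes\Lambda(\eta)$ | $k$ |
| $0<j\le nm_i$ | $k[S]\otimes\Lambda(E)$ | $k$ |
| $nm_i<j<n(m_i+1)$ | $k[S]\otimes\Lambda(\eta,E)$ | $\Lambda(E)$ |
| $j\ge n(m_i+1)$ | $k[S]\otimes\Lambda(E)$ | $k[S]\otimes\Lambda(E)$ |

The first and last maps are quasi-isomorphisms. So is the third, as one sees by using the generator $E-j\eta$ in place of $E$. The second is a quasi-isomorphism unless $j=0$ in $k$, in which case its source has zero differential. Such a pair $(i,j)$ exists exactly when $0<p\le n(h-1)$. The kernel on cohomology is generated by the corresponding $E_i(j)$ and $S_i(j)$. These come from $R$, and their lowest degree is $2m+1$. ✠

*Proof of Lemma (1.5.5).* Let $\mu\ne0$ be a $T$-weight of the cohomology. A Lie algebra acts trivially on its own cohomology, so $\mu\in pX$; this settles $p=0$. Otherwise, write $\mu=p\nu$. Since $p>h$ does not divide the index of the root lattice in $X$, the weight $\nu$ lies in the root lattice. It is then not minuscule, so $\langle\nu,\gamma^\vee\rangle\ge2$ for some coroot $\gamma^\vee$. Now $\mu$ is a sum of roots, each used at most $n$ times. If $\gamma^\vee_+$ is the dominant conjugate of $\gamma^\vee$, we get

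$$2p\le\langle\mu,\gamma^\vee\rangle\le n\sum_\alpha\max\{0,\langle\alpha,\gamma^\vee\rangle\}=n\langle2\rho,\gamma_+^\vee\rangle\le2n(h-1),$$

contrary to the hypothesis. ✠

*1.6. Sharpness of the bound*

We prove (1.3.1.ii). Suppose that $0<p\le N$ and that the total dimension is at most $2^{n\ell}$. By universal coefficients, the Betti numbers then equal the rational ones in every degree and every $T$-weight. In particular, $T$ acts trivially on the cohomology. There are two ranges to consider.

*The range $h<p\le n(h-1)$.* Let $K$ be the cone of $\kappa$, and take $m$ as in (1.5.4). By that lemma, $H^*_\Omega(K)$ has lowest degree $2m$, and contains there a class $c\ne0$ whose boundary in $H_\Omega^{2m+1}(F)$ comes from $\mathcal W$. By (1.5.3), $H^{2m-1}(K)=0$, and $c$ has non-zero image $\bar c\in H^{2m}(K)$. The boundary of $\bar c$ comes from $H^{2m+1}(\mathcal W)=0$. Hence $H^{2m}(F)\to H^{2m}(C)$ is injective but not surjective. This is a contradiction, because $F$ has the rational Betti numbers.

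*The range $p\le h$.* The $z$-weight zero part of the cohomology is $H^*(\mathfrak g)$, so it suffices to find a non-zero $T$-weight there. For $\mu\in pX$, the Lie algebra $\mathfrak t$ acts trivially on the $\mu$-weight space of the Koszul complex. In this weight, the Hochschild–Serre spectral sequence of $\mathfrak t\subset\mathfrak g$ has

$$E_2^{a,b}=H^a(\mathfrak g,\mathfrak t)_\mu\otimes\Lambda^b\mathfrak t^*.$$

If this is non-zero, the term with $b=0$ and least $a$ survives. The Euler characteristic of $H^*(\mathfrak g,\mathfrak t)_\mu$ is the coefficient of $e^\mu$ in

$$\prod_\alpha(1-e^\alpha)=\sum_{v,w\in W}\operatorname{sgn}(vw)\,e^{v\rho-w\rho}.$$

So we need a non-zero $\mu\in pX$ for which this coefficient does not vanish.

If $p<h$, choose a coroot $\beta^\vee$ of height $p$, and take $\mu=p\beta=\rho-s_\beta\rho$. Since $v\rho$ and $w\rho$ have the same length, $v\rho-w\rho=p\beta$ forces $w=s_\beta v$. All contributions thus have sign $-1$, and there is at least one.

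If $p=h$, then $G=SL_p$, since $h$ is even and greater than 2 outside type $A$. Take $\mu=p\omega_1=(p-1,-1,\dots,-1)$, and view $v\rho,w\rho$ as arrangements of $0,\dots,p-1$. Their difference is $\mu$ exactly when $v\rho$ begins with $p-1$ and $w\rho$ is obtained from it by adding 1, modulo $p$, to each entry. All contributions have the sign of a $p$-cycle. ✠

*1.7. The Peter–Weyl filtration*

Let $p$ now be as in (1.4.3), and put $\mathcal O=\mathcal O(\mathbf G)$. Duals of graded spaces are restricted duals, graded so as to have the same Hilbert series $\dim_q$.

Let $U$ be the algebra spanned by the $z$-homogeneous distributions at $1\in\mathbf G$. The big cell gives $U=U^-\otimes\mathrm{Dist}(T)\otimes A\otimes U^+$. Here, $U^\pm$ are generated by the divided powers of the root vectors $z^jx_{\pm\alpha}$, $\alpha>0$, and $A$ is dual to the ring of functions on $\ker(\mathbf T\to T)$. That ring is the $\ell$th tensor power of the self-dual Hopf algebra of symmetric functions. So $A$ is polynomial on the elements $\Lambda_{i,r}$, $r\ge1$, defined over $\mathbb Z$ by

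$$1+\sum_{r\ge1}\Lambda_{i,r}u^r=\exp\Big(-\sum_{r\ge1}(z^r\alpha_i^\vee)\,u^r/r\Big).$$

Thus $U$ is the hyperalgebra of $\mathfrak g[z]$ used in [BMM].

For dominant $\lambda$, let $A_\lambda$ be the quotient of $A$ by the $\Lambda_{i,r}$ with $r>\lambda_i$. Its Hilbert series is $1/(q)_\lambda$, where $(q)_\lambda=\prod_i\prod_{r=1}^{\lambda_i}(1-q^r)$. The *local Weyl module* $W_\lambda$ is the universal $U$-module generated by a vector of weight $\lambda$ which is killed by the augmentation ideals of $U^+$ and $A$, and by the $x_{-\alpha}^{(r)}$ with $\alpha>0$, $r>\langle\lambda,\alpha^\vee\rangle$. The Chevalley anti-involution turns it into a right module $W_\lambda^\circ$. We quote three results.

- **(a)** ([G], Lemma 7.5.) On vectors killed by the augmentation ideal of $U^+$, we have $(zx_{\alpha_i})^{(r)}x_{-\alpha_i}^{(r)}=\pm\Lambda_{i,r}$.
- **(b)** ([BMM], Corollary 1.5.3.) The dimension of $W_\lambda$ is finite and the same as over $\mathbb C$. This is the only source of the restriction in type $G_2$. Since $W_\lambda$ has a graded presentation over $\mathbb Z$, it follows that $w_\lambda:=\dim_qW_\lambda$ is also the same as over $\mathbb C$.
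- **(c)** ([FKM], Theorem A, with the freeness of global Weyl modules recalled there.) Over $\mathbb C$, the graded $G\times G$-module $\mathcal O$ has the same multiplicities as $\bigoplus_\lambda(W_\lambda\otimes A_\lambda\otimes W^\circ_\lambda)^*$.

Call a finite set $\pi$ of dominant weights *saturated* if it is closed downwards in the dominance order. Let $\mathcal O_\pi\subset\mathcal O$ be spanned by the matrix coefficients of the finite-dimensional $\mathbf G$-modules with weights in $W\pi$. It is a graded subcoalgebra, and is the largest submodule with such weights under right translation. It is finite-dimensional in each $z$-weight, since each $z$-weight space of $\mathcal O$ is a finite sum of copies of the regular representation of $G$.

The dual algebra $U_\pi=\mathcal O_\pi^*$ is a quotient of $U$, because distributions separate functions. It contains the weight idempotents $1_\mu$, $\mu\in W\pi$, whose sum is 1. Let $\lambda$ be maximal in $\pi$, and put

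$$P_\lambda=U_\pi1_\lambda,\qquad P_\lambda^\circ=1_\lambda U_\pi,\qquad J_\lambda=U_\pi1_\lambda U_\pi.$$

A function in $\mathcal O_\pi$ annihilates $J_\lambda$ exactly when the module it generates has no weight $\lambda$. So $J_\lambda^*=\mathcal O_\pi/\mathcal O_{\pi\setminus\lambda}$.

**(1.7.1) Proposition.** *Right multiplication by $A$ makes $P_\lambda$ a free $A_\lambda$-module, with $P_\lambda\otimes_{A_\lambda}k=W_\lambda$. The symmetric statement holds for $P^\circ_\lambda$, and multiplication gives an isomorphism $P_\lambda\otimes_{A_\lambda}P^\circ_\lambda\cong J_\lambda$.*

*Proof.* No weight in $W\pi$ exceeds $\lambda$. So $1_\lambda\in P_\lambda$ is killed by the augmentation ideal of $U^+$ and, on reflecting weights, by the $x_{-\alpha}^{(r)}$ with $r>\langle\lambda,\alpha^\vee\rangle$. The algebra $A$ commutes with $1_\lambda$, and by (a) it acts through $A_\lambda$. Also, $P_\lambda\otimes_{A_\lambda}k$ is a quotient of $W_\lambda$. By the graded Nakayama lemma, $P_\lambda$ is a quotient of the free $A_\lambda$-module $W_\lambda\otimes A_\lambda$, and similarly for $P_\lambda^\circ$. We get surjections

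$$W_\lambda\otimes A_\lambda\otimes W_\lambda^\circ\twoheadrightarrow P_\lambda\otimes_{A_\lambda}P_\lambda^\circ\twoheadrightarrow J_\lambda,\tag{1.7.2}$$

and it suffices to show that the composite is bijective. Removing maximal elements one at a time, we see that this amounts to equality in the resulting coefficientwise bound

$$\dim_q\mathcal O_\pi\le\sum_{\mu\in\pi}w_\mu^2/(q)_\mu.$$

Over $\mathbb C$, we may choose (1.7.2) to be $G\times G$-equivariant. Enumerate the dominant weights so that all initial segments are saturated and $\pi$ is one of them. The $J^*_\mu$ are then the layers of an exhaustive filtration of $\mathcal O$. The multiplicities in (c) are finite in each $z$-weight, so none of the maps (1.7.2) can have a kernel. Thus equality holds over $\mathbb C$, and over $\mathbb Q$.

Now intersect the rational $\mathcal O_\pi$ with the free $\mathbb Z$-module $\mathcal O(\mathbf G_{\mathbb Z})$. We obtain a subcomodule with torsion-free quotient and with weights in $W\pi$. Its reduction to $k$ embeds in $\mathcal O_\pi$. So the left side of the bound is at least as large over $k$ as over $\mathbb Q$, while by (b) the right side is unchanged. ✠

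Let $I(\lambda)=\{f\in\mathcal O: f(tx)=\lambda(t)f(x)\text{ for }t\in T\}$, a $\mathbf G$-module under right translation. Being induced from $T$, it is injective, and $\mathrm{Hom}_{\mathbf G}(V,I(\lambda))=V_\lambda^*$. Put

$$\nabla(\lambda)=I(\lambda)\cap\mathcal O_\pi=(P_\lambda^\circ)^*.$$

Its weights are $\le\lambda$, by the triangular decomposition of $U$. It is therefore the largest submodule of $I(\lambda)$ with this property, and does not depend on $\pi$.

**(1.7.3) Lemma.** *If the finite-dimensional $\mathbf G$-module $V$ has no weight $>\lambda$, then $\mathrm{Hom}_{\mathbf G}(V,\nabla(\lambda))=V_\lambda^*$, and $\mathrm{Ext}^a_{\mathbf G}(V,\nabla(\lambda))=0$ for $a>0$.*

*Proof.* The filtration of $\mathcal O$ used above induces one of $I(\lambda)$, with layers $(1_\lambda P_\mu\otimes_{A_\mu}P_\mu^\circ)^*$. The $A_\mu$-module $1_\lambda P_\mu$ is free of finite rank, being a graded summand of $P_\mu$. It vanishes unless $\mu\ge\lambda$, and has rank one for $\mu=\lambda$. So $Q=I(\lambda)/\nabla(\lambda)$ is an increasing union of finite extensions of modules $\nabla(\mu)$ with $\mu>\lambda$.

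For such $\mu$ we have $V_\mu=0$, whence $\mathrm{Hom}(V,Q)=0$. This gives the statements about $\mathrm{Hom}$ and $\mathrm{Ext}^1$. For $a\ge1$, we have $\mathrm{Ext}^{a+1}(V,\nabla(\lambda))=\mathrm{Ext}^a(V,Q)$. Since cohomology commutes with direct limits, we conclude by induction on $a$, simultaneously for all $\lambda$ which no weight of $V$ exceeds. ✠

**(1.7.4) Proposition.** *For the conjugation action, we have, coefficientwise,*

$$\sum_au^a\dim_qH^a(\mathbf G;J_\lambda^*)\ \le\ \prod_{i=1}^\ell\prod_{r=1}^{\lambda_i}\frac{1+uq^r}{1-q^r}.$$

*Proof.* Filter $A_\lambda$ by its ideals of elements of degree $\ge j$. By (1.7.1), this gives an exhaustive increasing filtration of $J^*_\lambda$. Its layers are sums of shifted copies of $W_\lambda^*\otimes(W_\lambda^\circ)^*$, with total graded multiplicity $1/(q)_\lambda$. The cohomology of one copy is $\mathrm{Ext}^*_{\mathbf G}(W_\lambda,(W_\lambda^\circ)^*)$.

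Let $L$ be the span of the polynomial generators of $A_\lambda$. As $P_\lambda^\circ$ is free, the dual of its Koszul complex is a resolution of $(W_\lambda^\circ)^*$ by the $\mathbf G$-modules $\Lambda^aL^*\otimes\nabla(\lambda)$. By (1.7.3), $\mathrm{Ext}^*(W_\lambda,\nabla(\lambda))$ is $k$, in degree and $z$-weight zero. Our Ext groups are thus computed by a complex with terms $\Lambda^aL^*$, whose Hilbert series is the numerator above. ✠

*1.8. The cocycles, and proofs of (1.4.3) and (1.4.2)*

We detect cohomology classes by restriction to $\mathbf T$. For $g\in\mathbf T$, write

$$\theta_i=\omega_i(g)'/\omega_i(g)=\sum_{j\ge1}\theta_i(j)z^{j-1}.$$

The $\theta_i(j)$ are additive characters of $\mathbf T$, namely the power sums among the symmetric functions. Over $\mathbb Z$, we have $\langle\theta_i(j),\Lambda_{a,r}\rangle=-\delta_{ia}\delta_{jr}$. Hence, in every characteristic, $H^*(\mathbf T;k)=\mathrm{Ext}^*_A(k,k)$ (graded Ext) is the exterior algebra $\Lambda(\theta)$ on the $\theta_i(j)$.

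*Proof of Theorem (1.4.3).* Say that a monomial in the $S_{\chi_i}(j)$ and $E_{\chi_i}(j)$ has *type* $\lambda$ if it has $\lambda_i$ factors of index $i$, for each $i$. With $(q)_c=\prod_{r=1}^c(1-q^r)$, Gauss's binomial formula reads

$$\sum_{b=0}^c\frac{u^bq^{b(b+1)/2}}{(q)_b\,(q)_{c-b}}=\prod_{r=1}^c\frac{1+uq^r}{1-q^r}.$$

The $b$th term counts the products of $b$ distinct $E$'s and $c-b$ $S$'s of a fixed index. So the monomials of type $\lambda$ are counted by the right side of (1.7.4).

As functions of $x$, the coefficients of $S_{\chi_i}=\operatorname{Tr}(x)$ and $E_{\chi_i}=\operatorname{Tr}(xg'g^{-1})$ are matrix coefficients of modules $V[z]/z^r$, with $V$ the Weyl module of highest weight $\omega_i$. Therefore, if $\lambda$ is maximal in a saturated set $\pi$, the monomials of type $\lambda$ are cocycles with values in $\mathcal O_\pi$.

Restrict functions to $\mathbf T$, and take the component of weight $\lambda$ under translation by $T$. This kills $\mathcal O_{\pi\setminus\lambda}$, and so induces a map

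$$H^*(\mathbf G;J^*_\lambda)\to\mathcal O(\mathbf T)\otimes\Lambda(\theta).$$

On monomials of type $\lambda$, only the highest weight of each trace contributes. The map is then the substitution

$$S_{\chi_i}\mapsto\omega_i(x),\qquad E_{\chi_i}\mapsto\omega_i(x)\,\theta_i.$$

The coefficients of the series $\omega_i(x)$ are algebraically independent. Those of $\omega_i(x)\theta_i$ are related to the $\theta_i(j)$ by an invertible triangular matrix over $\mathcal O(\mathbf T)$. So the monomials of type $\lambda$ have linearly independent images. By (1.7.4), they form a basis of $H^*(\mathbf G;J_\lambda^*)$.

In particular, $H^*(\mathbf G;\mathcal O_\pi)$ maps onto $H^*(\mathbf G;J_\lambda^*)$, and the long exact sequence of $\mathcal O_{\pi\setminus\lambda}\subset\mathcal O_\pi$ breaks into short ones. By induction, the monomials with types in $\pi$ form a basis of $H^*(\mathbf G;\mathcal O_\pi)$, and restriction to $\mathcal O(\mathbf T)\otimes\Lambda(\theta)$ is injective. Passing to the limit over $\pi$ gives the monomial basis of $H^*(\mathbf G;\mathcal O)$. Injectivity of the restriction shows that the $E$'s square to zero, even when $p=2$. ✠

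*Proof of Theorem (1.4.2).* Restrict to $\mathbf T$ and $\mathfrak t[[z]]$, with coordinates $x_a=\omega_a(x)$. Then $S_i$ becomes $\Phi_i(x)$, and $E_i$ becomes $\sum_a\partial_a\Phi_i(x)\,\theta_a$. Consider the Jacobian matrix of the $S_i(j)$, and the matrix expressing the $E_i(j)$ through the $\theta_a(j)$. Both are block triangular, with the generically invertible diagonal blocks $(\partial_a\Phi_i(x(0)))$. So the monomials in the $S_i(j)$, $E_i(j)$ are linearly independent, even after restriction. It remains to show that they span; the relations $E_i(j)^2=0$ then follow as before.

Let $\mathfrak m\subset\mathcal O(G)$ and $\mathcal I\subset\mathcal O$ be the ideals of the identity, and $\mathrm{Pol}^d$ the space of homogeneous polynomials of degree $d$ on $\mathfrak g[[z]]$. The map $\varphi$ of (1.1) is étale at 1, and so are the maps it induces on jets. It therefore identifies $\mathcal O/\mathcal I^{d+1}$ equivariantly with the algebra of polynomials on $\mathfrak g[[z]]$ modulo degrees $>d$. Taylor expansion gives a ring homomorphism

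$$\tau:H^*(\mathbf G;\mathcal O)\to\prod_dH^*(\mathbf G;\mathrm{Pol}^d),$$

for which $\tau\circ\varphi^*$ is the natural inclusion. Put $f_i=\Phi_i\circ\varphi$. Then $\tau S_{f_i}(j)=S_i(j)$. Since $d\varphi_1=\mathrm{Id}$, the class $\tau E_{f_i}(j)$ is $E_i(j)$ plus terms of higher polynomial degree.

Let $c\in H^*(\mathbf G;\mathrm{Pol}^d)$. By (1.4.3), $\varphi^*c$ is a polynomial in the $S_\chi(j)$ and $E_\chi(j)$. The Taylor components of each $\chi$ are invariant polynomials, so $\chi\equiv\Psi(f_1,\dots,f_\ell)$ modulo $\mathfrak m^{d+2}$, for some polynomial $\Psi$. If $f\in\mathfrak m^{d+1}$, all coefficients of $f(x(z))$ lie in $\mathcal I^{d+1}$. The chain rule then gives

$$S_\chi\equiv\Psi(S_{f_1},\dots,S_{f_\ell}),\qquad E_\chi\equiv\sum_i\partial_i\Psi(S_{f_1},\dots,S_{f_\ell})\,E_{f_i}\pmod{\mathcal I^{d+1}}.$$

So, modulo polynomial degrees $>d$, the class $c=\tau\varphi^*c$ is a linear combination of monomials in the $\tau S_{f_i}(j)$ and $\tau E_{f_i}(j)$. Their leading terms are the monomials in the $S_i(j)$ and $E_i(j)$, which are independent. Hence none with leading degree $<d$ can occur. Taking the component of degree $d$ expresses $c$ as required. ✠

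*1.9. The truncated Iwahori algebra*

We prove (1.4.5). Let $\mathbf I\subset\mathbf G$ be the inverse image of $B$, with Lie algebra $\hat{\mathfrak B}$. For $p=0$ or $p>h$, the structure sheaf of $G\times_B\mathfrak b$ has no higher cohomology, and its ring of sections is $\mathcal O(\mathfrak g)\otimes_{\mathcal O(\mathfrak t)^W}\mathcal O(\mathfrak t)$ ([BMR], §3.4). The scheme $\mathbf G\times_{\mathbf I}\hat{\mathfrak B}$ is obtained from $G\times_B\mathfrak b$ by the flat base change $\mathfrak g[[z]]\to\mathfrak g$, and $\mathcal O(\mathfrak t)$ is free over $\mathcal O(\mathfrak t)^W$. As in [FGT1], §2.9, Shapiro's spectral sequence gives

$$H^*(\mathbf I;\mathcal O(\hat{\mathfrak B}))=H^*(\mathbf G;\mathcal O(\mathfrak g[[z]]))\otimes_{\mathcal O(\mathfrak t)^W}\mathcal O(\mathfrak t).\tag{1.9.1}$$

By (1.4.2), this is free on the $S_i(j)$ and $E_i(j)$ with $j\ge1$, together with the coordinates $u_1,\dots,u_\ell$ of the $\mathfrak t$-component of $\sigma(0)$.

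Now repeat (1.5) with $\mathbf I$ in place of $\mathbf G$. Let $\mathcal W$ be the Weil algebra of $\hat{\mathfrak B}$. Let $C$ be its quotient by the condition $\sigma\in z^n\hat{\mathfrak B}$, so that $H^*(C)=H^*(\mathfrak B/z^n\mathfrak B)$. Let $F=\mathcal W\otimes k[v_1,\dots,v_\ell]\otimes\Lambda(\eta)$. Here the new generators are gauge-invariant, the $v_a$ are closed, of degree 2 and $z$-weight $n$, and the $d\eta$ run through

$$u_a;\qquad S_i(j)\ \text{ for }\ nm_i<j<n(m_i+1);\qquad S_i(nm_i+n)-\Phi_i(v).$$

Define $\kappa:F\to C$ by sending $\eta$ to zero and $v$ to the $\mathfrak t$-component of $\sigma(n)$.

The proof of (1.5.4) applies, with (1.9.1) in place of (1.4.2). The model $R_C$ is now free on the $v_a$, the $S_i(j)$ with $j>n(m_i+1)$, and the $E_i(j)$ with $j>nm_i$. The table changes in two places. The $u_a$ replace the $S_i(0)$. For $j=n(m_i+1)$, the new $\eta$ imposes the relation $S_i(j)=\Phi_i(v)$, which holds in $R_C$. So $\kappa$ is again an isomorphism in equivariant cohomology.

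Each root occurs $n$ times in $\mathfrak B/z^n\mathfrak B$, so the proof of (1.5.5) is unchanged. Lemma (1.5.3) holds because $\mathbf I$ is an extension of $T$ by a pro-unipotent group. Thus $\kappa$ is a quasi-isomorphism. Finally, subtracting primitives in $\mathcal W$ from the $\eta$'s exhibits $F$ as the tensor product of $\mathcal W$, the stated exterior algebra, and the Koszul complex of the regular sequence $\Phi_1(v),\dots,\Phi_\ell(v)$. ✠

**Appendix: Calculation for (1.5.6)**

Fix an invariant polynomial $\Phi$, and put $a=g'g^{-1}$, $e=\langle D\Phi(\sigma),\psi'\rangle$ and $E=\langle D\Phi(\sigma),a\rangle$. Equivariance of $D\Phi$ and the identity $d\sigma=-[\psi,\sigma]$ give, for any $\mathfrak g$-valued form $\xi$,

$$d\langle D\Phi(\sigma),\xi\rangle=\langle D\Phi(\sigma),\,d\xi+[\psi,\xi]\rangle.\tag{A.1}$$

Differentiating the formula for $d\psi$ in $z$ gives $d\psi'+[\psi,\psi']=\sigma'$. Hence

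$$de=\langle D\Phi(\sigma),\sigma'\rangle=\Phi(\sigma)'.\tag{A.2}$$

Next, the gauge transform (1.5.2) of $\psi$ satisfies

$$g\,(g^{-1}\psi g+g^{-1}dg)'\,g^{-1}=\psi'+[\psi,a]+da.$$

By equivariance and (A.1),

$$\delta e=\langle D\Phi(\sigma),\,da+[\psi,a]\rangle=dE.\tag{A.3}$$

As $\delta E=0$, we obtain $\mathbf d(E+e)=-dE+\delta e+de=\Phi(\sigma)'$. The coefficient of $z^{j-1}$ is (1.5.6). ✠
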